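\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\sys}{\operatorname{sys}}
\newcommand{\inj}{\operatorname{inj}}
\newcommand{\Leb}{\operatorname{Leb}}
\theoremstyle{plain}
\newtheorem{theo}{Theorem}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\numberwithin{equation}{section}

\begin{document}
\title{Rigidity of real REL flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a measure preserving map which intertwines two real REL
translations on strata of abelian differentials is affine. This classifies
the real REL flows up to measurable isomorphism and determines their
centralizers, in every genus $g\geq 2$. We also describe the self-joinings
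of these flows near the diagonal.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Q$ be a connected component of a stratum of area one abelian
differentials of genus $g\geq 2$ with $k\geq 2$ numbered zeros and no other
marked points. Let $m$ be its Lebesgue (Masur--Veech) probability measure.
By moving the zeros relative to each other and keeping all absolute periods
fixed, one traces out the leaves of the \emph{absolute period foliation}.
A horizontal motion of the zeros is specified by a vector
$z\in Z=\R^k/\R(1,\dots,1)$. It defines a measure preserving transformation
$R_z$ of $\Q$, a \emph{real REL translation}. For $z\neq0$ the group
$s\mapsto R_{sz}$ is a \emph{real REL flow}.

For the principal stratum, ergodicity of the foliation was proved in
\cite{McM14} for $g=2,3$ and in \cite{CDF23,H15} in general. Winsor
\cite{W21,W26} obtained ergodicity, and most leaf closures, for all connected
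strata. Hamenst\"adt \cite{H15} asked whether the real REL flows themselves
are ergodic. They have dense orbits \cite{W22}, and Chaika and Weiss
\cite{CW24} deduced from a measure classification on products of strata
that they are mixing of all orders, with countable Lebesgue spectrum.
They also showed that the entropy vanishes. Thus the classical invariants
do not tell any two of these flows apart.

Horocycle flows of hyperbolic surfaces have the same invariants, and Ratner
\cite{R82} discovered that all measurable isomorphisms between them are
algebraic. Real REL flows are much less regular. They are incomplete,
nearby orbits are torn apart at collisions of zeros, and there are divergent
orbits \cite{HW18} and orbit closures without affine structure \cite{O26}.
Our main result is that they nevertheless satisfy Ratner's rigidity theorem.

\begin{theo}\label{main}
Let $(\Q_1,m_1)$, $(\Q_2,m_2)$ be components of strata as above, possibly of
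different genera, and let $z_1,z_2\neq0$. Let $\varphi:\Q_1\to\Q_2$ be a
measurable map with $\varphi_*m_1=m_2$ and
$\varphi\circ R_{z_1}=R_{z_2}\circ\varphi$ almost everywhere. Then almost
everywhere
\[
\varphi=\begin{pmatrix}\alpha&\beta\\0&\pm\alpha^{-1}\end{pmatrix}
\circ R_w\circ\pi ,
\]
where $\pi$ is a renumbering of the zeros, $w\in Z$, and
$z_2=\alpha\,\pi(z_1)$.
\end{theo}

Here ${\rm diag}(1,-1)$ acts by complex conjugation. Every map of this form
is a conjugacy, so we obtain

\begin{coro}
\begin{enumerate}
\item The real REL flows of $(\Q_1,z_1)$ and $(\Q_2,z_2)$ are measurably
isomorphic if and only if, after renumbering the zeros, $\Q_2$ is $\Q_1$ or
its complex conjugate and $z_2$ is a multiple of $z_1$. Otherwise neither
flow is a factor of the other.
\item For $z\neq0$, the measure preserving maps which commute with $R_z$ form
a group. The horocycle flow and the real REL translations generate a
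subgroup of finite index, isomorphic to $\R^k$.
\end{enumerate}
\end{coro}

In particular, the abstract transformation $R_z$ determines the genus and the
orders of the zeros, and a stratum with at least three zeros carries a
continuum of pairwise non-isomorphic real REL flows.

The main step is a statement about \emph{joinings}, that is, about
probability measures on $\Q\times\Q$ with both marginals equal to $m$ which
are invariant under the flow $R_{sz}\times R_{sz}$. Write $u_r$ for the
horocycle flow and $d$ for the distance of Avila, Gou\"ezel and Yoccoz.

\begin{theo}\label{local}
Let $z\neq0$. For every $\kappa>0$ there is $\epsilon>0$ such that every
joining $\nu$ satisfies
\[
\nu\{(x,x')\mid d(x,x')\leq\epsilon,\ x'\neq u_rR_wx
\text{ for all } r\in\R,\ w\in Z\}\leq\kappa .
\]
\end{theo}

We do not know whether every ergodic joining is the product measure or a
graph.

Section \ref{rel} collects background. In Section \ref{cocycle} we estimate
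the growth of cohomology classes along REL orbits. Section \ref{averages}
contains the quantitative form of ergodicity which we need, so no measure
classification on products of strata is used. Theorem \ref{local} is proved
in Section \ref{joinings} and Theorem \ref{main} in Section \ref{conj}.
The plan of first making a conjugacy equivariant under the normalizer of the
flow is Ratner's \cite{R82,R86}. The induction on scales in Section
\ref{joinings} is modeled on the arguments with matching blocks in
\cite{R86,LW25}.

\section{The real REL foliation}\label{rel}

The letters $C,\delta$ denote positive constants which may change from line
to line. They may depend on auxiliary parameters such as $\eta$, except that
$C$ is independent of $\eta$ in an expression $C\eta$. A family of sets
depending on a large parameter $t$ is \emph{negligible} if the measures are
at most $Ce^{-\delta t}$.

For $x=(X,\omega)\in\Q$ with zero set $\Sigma$, put $H(x)=H^1(X,\Sigma;\R)$
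and $[\omega]=a+ib$. The kernel of the projection $p:H(x)\to H^1(X;\R)$ is
$Z$, which we equip with its euclidean norm $|\cdot|$. The intersection form,
pulled back to $H(x)$, satisfies $\la a,b\ra=1$. Put
\[
\hat H(x)=\{v\in H(x)\mid\la v,a\ra=\la v,b\ra=0\},\qquad
H_0(x)=p\hat H(x).
\]
For $v\in H(x)\otimes\mathbb C$ let $x+v$ be the endpoint of the straight
segment from $x$ with derivative $v$ in period coordinates, if this segment
exists. Its area need not be one. We always identify cohomology groups by
parallel transport along such segments and along $SL(2,\R)$-orbits. Then
$h(x+v)=hx+hv$ for $h\in GL(2,\R)$.

For $w\in Z$ we have $R_wx=x+w$, and we put $J_wx=x+iw$. The point $R_wx$ is
defined whenever $x$ has no horizontal saddle connection \cite{MinW14}. Let
$g_t={\rm diag}(e^t,e^{-t})$, let $u_r$ and $\bar u_r$ be the upper and lower
unipotent matrices, and let $U=\{u_r\}$, $P=\{g_tu_r\}$. Then
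$u_rR_w=R_wu_r$ and $g_tR_w=R_{e^tw}g_t$, and $P\ltimes Z$ acts on $(\Q,m)$
preserving the measure. The rotation by $\pi/2$ conjugates $R_w$ to $J_w$ and
$g_t$ to $g_{-t}$.

The action of $P\ltimes Z$ is essentially free. Indeed, if $g_tu_rR_wx=x$,
then $b$ is an eigenvector with positive eigenvalue of the resulting integral
automorphism of $H(x)$. For almost every $x$ this automorphism must be the
identity, whence $t=0$ and $rb+w=0$.

We use the norm $\|v\|_x=\sup_\sigma|v(\sigma)|/|\omega(\sigma)|$, where
$\sigma$ runs through the saddle connections, and the quotient norm on
$H^1(X;\R)$. The norm is continuous and defines a complete Finsler metric $d$
\cite[Section 2.2]{AGY06}. Along a path of length $l$, the norm of a parallel
class changes by a factor at most $e^l$ \cite[Proposition 5.5]{AG13}. By
integration, $x+v$ exists if $\|v\|_x\leq1/2$, and
\begin{equation}\label{chart}
(1-\|v\|_x)\|\cdot\|_x\leq\|\cdot\|_{x+v}\leq(1-\|v\|_x)^{-1}\|\cdot\|_x .
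\end{equation}
If $d(x,x')$ is small, then $x'=x+v$ with $\|v\|_x\leq2d(x,x')$. If
$\|v\|_{R_{sw}x}\leq1/2$ for $0\leq s\leq1$, then $R_w(x+v)=R_wx+v$.

The definition gives $\|a\|_x,\|b\|_x\leq1$ and
$\|hv\|_{hx}\leq\|h\|^2\|v\|_x$ for $h\in SL(2,\R)$. For real $v$ it gives
\begin{equation}\label{mono}
e^{-|t|}\|v\|_x\leq\|v\|_{g_tx}\leq e^{|t|}\|v\|_x .
\end{equation}
If $v,w$ are real and of norm $1/4$, then the areas of $x\pm(v+iw)$ are
positive, so $1+\la v,w\ra>0$. Hence
\begin{equation}\label{form}
|\la v,w\ra|\leq16\|v\|_x\|w\|_x ,
\end{equation}
and the projections for $H(x)=\R a\oplus\R b\oplus\hat H(x)$ are uniformly
bounded.

Let $\sys(x)$ be the length of a shortest saddle connection. By \cite{MS91}
we have $m\{\sys<\rho\}\leq C\rho^2$, and if $\sys(x)\geq\rho$, then the
triangles of a Delaunay triangulation have circumradius at most $C/\rho$.
There are finitely many combinatorial types of such triangulations. For each
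type fix an integral basis of $H(x)$ and an integral symplectic basis of
$H^1(X;\R)$. We call the resulting coordinates \emph{edge coordinates}.
Represent classes by forms which are constant on each triangle. This shows
that $\|\cdot\|_x$ agrees with the euclidean norm in edge coordinates up to a
factor $C\rho^{-C}$. For $w\in Z$ we have
\begin{equation}\label{relnorm}
\rho|w|/C\leq\|w\|_x\leq C|w|/\rho .
\end{equation}
The measure of a subset of $\Q$ is a constant multiple of the volume, in edge
coordinates, of the cone over it.

\begin{lemma}\label{distortion}
Let $|z|=1$ and $K,S\geq1$. For $x$ outside a set of measure $C/K$, the norms
$\|\cdot\|_{R_{sz}x}$ with $|s|\leq S$ agree with $\|\cdot\|_x$ up to the
factor $KS^2$.
\end{lemma}
\begin{proof}
Assume $K\geq2$ and let $2e^{2t}=KS^2$. By \eqref{chart} and \eqref{mono}
it suffices that $\|e^{-t}Sz\|_{g_{-t}x}\leq1/2$. This holds if
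$\sys(g_{-t}x)\geq CK^{-1/2}$.
\end{proof}

The action of $SL(2,\R)$ on $L^2(m)$ has a spectral gap \cite{AGY06,AG13}.
Hence \cite{R87} functions of mean zero satisfy
\begin{equation}\label{gap}
\Bigl|\int f_1(hx)f_2(x)\,dm\Bigr|\leq
C\|h\|^{-\delta}\prod_{i=1,2}(\|f_i\|_2+\|\partial_\theta f_i\|_2),
\end{equation}
where $\partial_\theta$ generates the rotations. We include a proof of the
following variant of the large deviation bound of Ara\'ujo and Bufetov
\cite{AB11}.

\begin{lemma}\label{deviation}
Let $B\subset\Q$ be closed and $\eta>0$. The set of $y$ for which
$g_{[0,t]}y$ spends time more than $(m(B)+\eta)t$ in $B$ is negligible.
\end{lemma}
\begin{proof}
Choose a compact symmetric neighborhood $O$ of the identity in $SL(2,\R)$
with $m(OB)<m(B)+\eta$. Let $h_1,h_2,\dots$ be independent, with a common
smooth density supported in a much smaller neighborhood. Let $y_0$ be
independent of these with law $m$, and put $y_j=h_jg_\tau y_{j-1}$ for a
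large $\tau$. The shadowing lemma for the geodesic flow of the hyperbolic
plane gives $h\in SL(2,\R)$, depending only on the $h_j$, such that the
forward orbit of $hy_0$ follows the segments $g_{[0,\tau]}y_j$ up to elements
of $O$, with a time error at most one per segment. The point $hy_0$ has law
$m$.

Let $E$ be the set of $y$ for which $g_{[0,\tau]}y$ spends time more than
$(m(B)+2\eta)\tau$ in $OB$, and let $M$ be the transition operator of the
chain. As $\tau\to\infty$ we have $m(E)\to0$, and by \eqref{gap} the norm of
$M^2$ on functions of mean zero tends to zero. So for given $\kappa>0$ we may
assume $\|1_EM^j1_E\|\leq\kappa$ for all $j\geq2$. The probability that
$y_j\in E$ for all $j$ in a given set $I$ is then at most $\kappa^{|I|/2-1}$.
Sum over $I\subset\{1,\dots,n\}$ with $|I|\geq\eta n$. For small $\kappa$
this proves the lemma with $C\eta$ in place of $\eta$.
\end{proof}

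The Lyapunov exponents of $g_t$ on $H_0$ are nonzero, of absolute value less
than one \cite{F02}, and simple \cite{AV07}. Let $\lambda\in(0,1)$ be the
largest one. It is also the largest exponent on $\hat H$, since the exponents
on $Z$ vanish. Let $\ell^\pm\subset H_0$ be the Oseledets lines for
$\pm\lambda$. A class has forward exponent $\lambda$ if and only if it pairs
nontrivially with $\ell^-$. The line $\ell^+$ is invariant under $P$, the line
$\ell^-$ is invariant under the lower triangular group, and the rotation by
$\pi/2$ exchanges them.

The \emph{essential span} of a measurable family of lines is the smallest
subspace containing almost all of them. The essential span of the lines
$\ell^-(hx)$, $h\in SL(2,\R)$, is an $SL(2,\R)$-invariant subbundle of $H_0$.
The algebraic hull of $H_0$ is $Sp(2g-2,\R)$ \cite[Theorem 1.2]{EFW18}.
Therefore, for almost every $x$,
\begin{equation}\label{span}
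\text{both }\{\ell^-(e^{i\theta}x)\}_\theta\text{ and }
\{\ell^+(\bar u_rx)\}_r\text{ have essential span }H_0(x).
\end{equation}

\section{The Kontsevich--Zorich cocycle along REL orbits}\label{cocycle}

From now on until Section \ref{conj}, $z$ is a unit vector and $R_s=R_{sz}$.
The Hodge theoretic computation in the next proof is the one of Kontsevich and
Forni \cite{F02}, carried out on leaves of the absolute period foliation
instead of Teichm\"uller disks.

\begin{lemma}\label{moves}
For almost every $y$ and every $0\neq c\in H_0(y)$, we have
$\la c,\ell^-(R_sy)\ra\neq0$ for almost every $s$.
\end{lemma}
\begin{proof}
Let $W_r(y)$ be the essential span of the lines $\ell^-(R_sy)$ with $|s|<r$.
Since $W_{e^tr}(g_ty)=W_r(y)$, the law of $\dim W_r$ is independent of $r$.
So $W=W_r$ is almost surely independent of $r$. It is invariant under $g_t$
and $R_s$, and it contains $\ell^-$.

Assume that the lemma is false. Let $q_r(y)$ be the proportion of tuples
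$(s_i)\in[-r,r]^{2g-2}$ for which the lines $\ell^-(R_{s_i}y)$ are linearly
dependent. By the Lebesgue density theorem, $q_r\to1$ as $r\to0$ on a set of
positive measure. This set is $g_t$-invariant and hence conull. The law of
$q_r$ is independent of $r$, so $q_r=1$ almost everywhere. Thus $W\neq H_0$.

Let $v\in\R a+Z$ with $\|v\|_y\leq1/4$. Then $H_0(y+iv)=H_0(y)$, and
$\ell^-(y+iv)=\ell^-(y)$ by \eqref{chart} and \eqref{mono}. The same applies
to $R_s(y+iv)=R_sy+iv$ for small $s$. So $W$ is also invariant under
$\bar u_r$ and $J_{sz}$. By \eqref{span} it does not contain $\ell^+$. Being
a sum of Oseledets lines, it is symplectically orthogonal to $\ell^-$. Thus
$V=W\cap W^\perp$ is isotropic and contains $\ell^-$. It is invariant under
$R_{sz}$ and $J_{sz}$, so it is essentially constant on almost every small
complex disk $\zeta\mapsto y+\zeta z$.

On such a disk let $f$ be the logarithm of the Gram determinant of a constant
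basis of $V$ for the Hodge inner product. The gradient $\nabla f$ and the
Laplacian $\Delta f$ along the disks do not depend on the basis. They are
measurable on $\Q$ and bounded on compact sets. To compute them at $y$, extend
an orthonormal basis of $V$ to an orthonormal symplectic basis of
$H^1(X;\R)$. The Hodge inner product at $y+\zeta z$ has the matrix
\[
\begin{pmatrix}B^{-1}&-B^{-1}A\\-AB^{-1}&B+AB^{-1}A\end{pmatrix},
\]
where the period matrix $\Pi=A+iB$ is holomorphic in $\zeta$, with suitable
sign conventions, and $\Pi(0)=iI$. Write $g\times g$ matrices in blocks, the
first one corresponding to $V$. For $B=I+E$ we have
\[
f=-\operatorname{tr}E_{11}+\tfrac12|E_{11}|^2+|E_{12}|^2+O(|E|^3)
\]
in the Hilbert--Schmidt norm. As $E$ is harmonic,
\[
\Delta f=|\Pi'_{11}|^2+2|\Pi'_{12}|^2,\qquad
|\nabla f|^2=|\operatorname{tr}\Pi'_{11}|^2\leq g\,\Delta f .
\]

Let $\chi$ be $0$ where $\sys\leq\rho^2$, $1$ where $\sys\geq\rho$, and
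affine in $\log\sys$ in between. The systole is Lipschitz along the disks and
$m\{\sys<r\}\leq Cr^2$, so $\int|\nabla\chi|^2dm\leq C/|\log\rho|$.
Integration by parts along the disks gives
$\int\chi^2\Delta f=-2\int\chi\nabla\chi\cdot\nabla f$. By the Cauchy--Schwarz
inequality, $\int\chi^2\Delta f\leq4g\int|\nabla\chi|^2$. Letting $\rho\to0$
shows that $\Delta f=0$.

Hence $V$, and with it $\ell^-$, lies in the kernel of the derivative of the
Hodge inner product along the disks. This kernel does not change if $y$ is
rotated, so it contains $H_0$ by \eqref{span}. It also contains $pa$ and $pb$,
because the Hodge star maps $pa$ to $pb$ at every point of the disk. Thus the
period matrix is constant on the disks. By the Torelli theorem so is the
Riemann surface, and then so is $\omega$, which is determined by its absolute
periods. This contradicts $z\neq0$.
\end{proof}

The counting argument which makes this quantitative is of the kind used for
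horocycle arcs in \cite{AAE21}.

\begin{proposition}\label{growth}
Let $\eta>0$. The following holds for $y$ outside a negligible set, with
constants independent of the unit vector $z$.
\begin{enumerate}
\item $\|v\|_{g_{\pm t}y}\leq e^{(\lambda+\eta)t}\|v\|_y$ for all
$v\in\hat H(y)$.
\item For every $c\in H_0(y)$ we have
$\|c\|_{g_tR_sy}\geq e^{(\lambda-\eta)t}\|c\|_y$ for all $s\in[-1,1]$ outside
a set of measure $e^{-\delta t}$.
\item There is $\xi\in\hat H(y)$ with $\|p\xi\|_y=1$,
$\|\xi\|_y\leq e^{\eta t}$ and $\|\xi\|_{g_ty}\leq e^{-(\lambda-\eta)t}$.
\end{enumerate}
\end{proposition}
\begin{proof}
It suffices to prove this with $C\eta$ in place of $\eta$. By \eqref{mono},
the function $n(u)=\log\|v\|_{g_uy}$ is $1$-Lipschitz. So for fixed $\tau$,
\begin{equation}\label{telescope}
n(t)-n(0)=\frac1\tau\int_0^t(n(u+\tau)-n(u))\,du+O(\tau).
\end{equation}
For large $\tau$, the closed set where the time $\tau$ cocycle on $\hat H$
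has norm at least $e^{(\lambda+\eta)\tau}$ has measure less than $\eta$. Now
(1) follows from Lemma \ref{deviation} and rotation.

For (2) it suffices by compactness to treat all $z$ near a given $z_0$.
Choose $\kappa>0$ with $\kappa^\eta\leq1/4$. Choose a compact set $K$, whose
interior has measure greater than $1-\eta$, on which $R_{sz_0}$ is defined for
$|s|\leq1$. If $R_{sz}y$ is defined for $|s|\leq 1$ and $0\neq c\in H_0(y)$,
put
\[
A(y,z,c)=\{s\in[-1,1]\mid R_{sz}y,\ g_\tau R_{sz}y\in K,\
\|c\|_{g_\tau R_{sz}y}\leq e^{(\lambda-\eta)\tau}\|c\|_{R_{sz}y}\}.
\]
Call $(y,z)$ \emph{good} if for all $c$ the closed $e^{-\tau}$-neighborhood of
$A(y,z,c)$ has measure less than $\kappa$. The compact set $A(y,z,c)$ varies
upper semicontinuously, so this is an open condition.

For $z=z_0$, the points of this neighborhood satisfy the displayed inequality
up to a factor depending only on $K$. If $c_\tau\to c\neq0$ as
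$\tau\to\infty$, then by Lemma \ref{moves} and the Oseledets theorem,
$\tau^{-1}\log\|c_\tau\|_{g_\tau R_{sz_0}y}\to\lambda$ for almost all $s$.
So for almost every $y$, the pair $(y,z_0)$ is good for all large $\tau$. Fix
$\tau$ with $e^\tau\in\mathbb N$ and an open set $G$ with $m(G)>1-\eta$, such
that $(y,z)$ is good for $y\in G$ and $z$ near $z_0$.

Now fix $y,z,c$. Call $(u,s)$ \emph{slow} if $y'=g_uR_sy\in G$ and
$0\in A(y',z,c)$. For $u\in[0,\tau)$ consider the nested partitions of the
$s$-axis into intervals of length $e^{-u-j\tau}$. Suppose that an interval of
level $j$ contains a point $s$ with $(u+j\tau,s)$ slow. By goodness, the
intervals of level $j+1$ which contain such a point fill at most the fraction
$\kappa$ of it. So the set of $s\in[-1,1]$ which are slow at all levels in a
given set $I$ has measure at most $4\kappa^{|I|}$. With
$n=\lceil t/\tau\rceil$, the set of $s$ which are slow at $\eta n$ of the first
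$n$ levels has measure at most $4\cdot2^{-n}$.

Integrate over $u\in[0,\tau)$. For $s$ outside a set of measure $C2^{-n}$, the
times $u\in[0,t]$ with $(u,s)$ slow have measure at most $3\eta t$. By Lemma
\ref{deviation}, for $(y,s)$ outside a negligible set which does not depend on
$c$, the orbit of $R_sy$ spends time at most $3\eta t$ outside $G\cap K$. Now
(2) follows from \eqref{telescope}, Fubini's theorem and Lemma
\ref{distortion}.

By (2), Lemma \ref{distortion} and invariance of $m$, the time $t$ cocycle on
$H_0$ has norm at least $e^{(\lambda-C\eta)t}$ outside a negligible set. By
rotation the same is true for time $-t$. Apply this at $g_ty$, lift the most
expanded class to a class $\xi$ of the same norm at $g_ty$, and use (1). This
gives (3).
\end{proof}

\begin{corollary}\label{vertical}
For $0\neq w\in Z$, the set of $y$ with
$\|c\|_{J_wy}\leq|w|^\lambda\|c\|_y$ for all $c\in H_0(y)$ has measure at most
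$C|w|^{-\delta}$.
\end{corollary}
\begin{proof}
By rotation we may replace $J_w$ by $R_w$. Let $w=e^tz$ and $s\in[1/2,1]$.
Conjugation with $g_{\log s}$ shows that the measure is at most that of the
set of $y$ with $\|c\|_{g_tR_sy}\leq4e^{\lambda t}\|c\|_{g_ty}$ for all $c$.
Take $c=p\xi$ from part (3) of the proposition, average over $s$ and use
part (2).
\end{proof}

\section{Ergodic averages}\label{averages}

The strong unstable leaves carry Heisenberg vector fields whose commutators
point along the horocycle flow. We use such a commutator, in the spirit of
Dolgopyat's use of non-integrability \cite{D98}, to reduce REL averages to
horocycle averages.

\begin{proposition}\label{ergodic}
If $f:\Q\to[-1,1]$ is $\Lambda$-Lipschitz and $\Lambda,L\geq1$, then
\[
\Bigl\|\frac1L\int_0^Lf\circ R_s\,ds-\int f\,dm\Bigr\|_2\leq
C\Lambda L^{-\delta}.
\]
\end{proposition}
\begin{proof}
Assume $\int f\,dm=0$. Let $L=e^t$ and $F=f\circ g_t$. It suffices to bound
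\[
\int_{-1}^1\Bigl|\int F(y)F(R_sy)\,dm(y)\Bigr|\,ds
\]
by $C\Lambda L^{-\delta}$. Fix $\theta>1/2$ and $\epsilon>0$ with
$(1+\lambda)\theta+4\epsilon<1$ and $3\epsilon<\lambda(2\theta-1)$. Let $\eta$
be much smaller than $\epsilon$, and put $t_1=\theta t$,
$r=L^{-1+3\epsilon}$, $D=L^{-1+\epsilon}$.

\emph{Step 1: Localization.} In $b^\perp=\{v\in H(y)\mid\la v,b\ra=0\}$
consider the convex set
\[
B(y)=\{v\in b^\perp\mid\|v\|_y\leq r,\ |\la a,v\ra|\leq r^2\}.
\]
If $y$ has law $m$ and $v$ is uniform in $B(y)$, then the law of $y+v$ is at
most $(1+Cr)m$. Indeed, $m$ has Lebesgue conditional measures on the leaves
$y+b^\perp$, so $dm\,dv$ is invariant under $(y,v)\mapsto(y+v,-v)$. For
$v\in B(y)$ we have $-v\in(1+Cr)B(y+v)$. The volumes of $B(y+v)$ and $B(y)$
agree up to a factor $1+Cr$, by \eqref{chart}, \eqref{form} and the volume
preserving shear $w\mapsto w+\la v,w\ra b$.

Fix $(y,s)$ outside a negligible set, write $\mathbf E$ for the average over
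$v\in B=B(y)$, and put $\Phi(v)=F(y+v)$, $\Psi(v)=F(R_sy+v)$. By Lemma
\ref{distortion} we have $R_s(y+v)=R_sy+v$, so we have to estimate
$\mathbf E\,\Phi\Psi$. We write $\approx$ for equality up to an error whose
absolute value has integral at most $C\Lambda L^{-\delta}$ over $(y,s)$.

\emph{Step 2: Two flows.} Choose $\xi\in\hat H(y)$ by Proposition
\ref{growth}(3) for the time $t_1$. By part (2),
$\|p\xi\|_{g_{t_1}R_sy}\geq e^{(\lambda-\eta)t_1}$. We may assume
$\sys(g_{t_1}R_sy)\geq L^{-\eta}$. Then symplectic duality in edge coordinates
gives $\xi'\in\hat H(y)$ with
\[
\la\xi,\xi'\ra=1,\qquad\|\xi'\|_{g_{t_1}R_sy}\leq L^{C\eta}e^{-\lambda t_1}.
\]
By part (1) and Lemma \ref{distortion}, $\|\xi'\|_y\leq L^{C\eta}$. Define
volume preserving flows on $b^\perp$ by
\[
T^\tau v=v+\tau(\xi-\la v,\xi\ra b),\qquad
S^\sigma v=v+\sigma(\xi'-\la v,\xi'\ra b).
\]
They satisfy
\begin{equation}\label{heis}
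S^\sigma T^\tau v=T^\tau(S^\sigma v-2\sigma\tau b).
\end{equation}
Let $|\sigma|,|\tau|\leq D$. The maps $T^\tau$, $S^\sigma$ and the translation
by $2\sigma\tau b$ move points of $B$ by vectors in $CL^{-\epsilon}B$. So they
change the $\mathbf E$-average of a bounded function by $O(L^{-\epsilon})$.

We claim that
\begin{equation}\label{almost}
\mathbf E|\Phi\circ T^\tau-\Phi|\approx0,\qquad
\mathbf E|\Psi\circ S^\sigma-\Psi|\approx0 .
\end{equation}
Write $v\in B$ as the sum of $\la a,v\ra b$ and a vector in $\hat H(y)$. Then
\[
\|e^{t_1}v\|_{g_{t_1}y}\leq L^{C\eta}e^{(1+\lambda)t_1}r+e^{2t_1}r^2\leq1/2 .
\]
The vector $\xi_v=\xi-\la v,\xi\ra b$ lies in $\hat H(y+v)$. Since
$\|b\|_{g_{t_1}y}\leq e^{t_1}$, the estimates \eqref{chart} and \eqref{form}
give $\|\xi_v\|_{g_{t_1}(y+v)}\leq C\|\xi\|_{g_{t_1}y}$. By Step 1,
Proposition \ref{growth}(1) for the time $t-t_1$ applies at $g_{t_1}(y+v)$
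outside a negligible set of $(y,v)$. Then
\[
\|e^t\tau\xi_v\|_{g_t(y+v)}\leq L^{\epsilon-\lambda(2\theta-1)+C\eta}
\leq L^{-\epsilon},
\]
which proves the first claim. The second is the same computation at $R_sy$.

\emph{Step 3: The commutator.} By \eqref{almost},
$\mathbf E\,\Phi\Psi\approx\mathbf E\,(\Phi\circ S^\sigma)\Psi$. Average over
$\sigma\in[0,D]$ and apply the Cauchy--Schwarz inequality. It remains to show
that $\mathbf E\,\Phi\cdot(\Phi\circ S^\sigma)\approx0$ for
$DL^{-\epsilon}\leq|\sigma|\leq D$. Substituting $T^\tau v$ for $v$ and using
\eqref{heis} and \eqref{almost}, we find
\[
\mathbf E\,\Phi(v)\Phi(S^\sigma v)\approx
\mathbf E\,\Phi(S^{-\sigma}v)\Phi(v-2\sigma\tau b).
\]
Now $\Phi(v-2\sigma\tau b)=f(u_{-2\sigma\tau L^2}\,g_t(y+v))$. Its average over
$\tau\in[0,D]$ is a horocycle average of $f$ of length at least $L^\epsilon$.
By Step 1 and \eqref{gap}, the mean absolute value of this average is at most
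$C\Lambda L^{-\delta}$.
\end{proof}

In particular the flow is ergodic. Then $R_s$ is ergodic for all but countably
many $s$, and hence for all $s\neq0$ by conjugation with $g_t$.

The line $\ell^+$ is invariant under $R_s$, since the backward orbits of $x$
and $R_sx$ are asymptotic. The growth estimates say nothing about the action
on this line, and we need the following substitute.

\begin{lemma}\label{novector}
There is no measurable $R_s$-invariant section $\pm\xi$ of
$(\ell^+\setminus\{0\})/\pm1$.
\end{lemma}
\begin{proof}
By ergodicity such a section is unique up to a scalar. Since $P$ normalizes
the flow, it multiplies the section by a character. This character is trivial
on $U$, and recurrence shows that $\xi(g_tx)=\pm e^{-\lambda t}\xi(x)$. So for
almost every $x$, the class $\pm\xi(hx)$ is a function of the second row of
$h\in SL(2,\R)$ which is positively homogeneous of degree $\lambda$. The
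function $\la\xi(x),\xi(ix)\ra^2$ is $g_t$-invariant and hence a constant
$C_0$. It is positive because $\xi(ix)\in\ell^-(x)$. By homogeneity,
\[
\la\xi(\bar u_rx),\xi(\bar u_{r'}x)\ra^2=C_0|r-r'|^{2\lambda}
\]
for almost all $r,r'$. The kernel on the left has finite rank. Since
$0<2\lambda<2$, the function $|r-r'|^{2\lambda}$ of $r$ fails to be smooth
exactly at $r'$. So the kernel on the right has infinite rank, a
contradiction.
\end{proof}

\section{Joinings near the diagonal}\label{joinings}

In this section $\nu$ is a joining, and all constants are independent of
$\nu$. Two REL orbits may separate and come close again many times. We first
show that, for most pairs of nearby points, one identification of the absolute
cohomology groups persists through these separations.

A \emph{marking} of a pair $(x,x')$ is a symplectic isomorphism
$\gamma:H^1(X';\Z)\to H^1(X;\Z)$. If $x'=x+v$ with $\|v\|_x\leq1/2$, then the
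segment defines a \emph{local marking}. Markings are transported along the
diagonal actions of $R_s$ and $g_t$. For $c\in H^1(X;\R)$ with component $c_0$
in $H_0(x)$ put
\[
|c|_{x,t}=|\la c,a\ra|+|\la c,b\ra|+e^{\lambda t}\|c_0\|_{g_{-t}x}.
\]
Let $D_t(\gamma)$ be the bilipschitz constant of $\gamma$ for the norms
$|\cdot|_{x',t}$ and $|\cdot|_{x,t}$.

\begin{lemma}\label{noauto}
There is $\eta_0>0$ such that the set of $x$ for which $(x,x)$ has a marking
$\mu\neq\pm1$ with $D_t(\mu)\leq e^{\eta_0t}$ is negligible.
\end{lemma}
\begin{proof}
Let $G=Sp(2g,\R)$ and $\Gamma=Sp(2g,\Z)$, with the basis ordered so that
$\la e_1,e_2\ra=1$. The $G$-invariant measure on the pairs $(a,b)=(fe_1,fe_2)$,
$f\in G$, is the cone measure of the Lebesgue measure on $\R^{4g}$. Let
$\mathcal B(\rho)$ be the set of $f\in G$ for which there is
$\mu\in\Gamma\setminus\{\pm1\}$ with
\[
\|f^{-1}\mu f\|\leq\rho^{-\theta},\qquad
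{\rm dist}(f^{-1}\mu fe_1,\ \R e_1+\R e_2)\leq\rho .
\]
We claim that ${\rm vol}(\Gamma\backslash\mathcal B(\rho))\leq C\rho^\delta$
if $\theta>0$ is small. Put $N=\rho^{-\theta}$. By reduction theory, the
elements with $\|f\|\leq N$ represent all of $\Gamma\backslash G$ up to volume
$CN^{-\delta}$. For these, $\|\mu\|\leq N^3$ and
$|\mu a\wedge a\wedge b|\leq CN^3\rho$. As $\mu$ is not scalar and $g\geq2$,
some coordinate of $\mu a\wedge a\wedge b$ is a nonzero homogeneous cubic
polynomial in $(a,b)$ with integer coefficients. By the sublevel set estimate
for polynomials, each $\mu$ contributes volume at most $CN^C\rho^{1/3}$. There
are at most $CN^C$ matrices $\mu$, and the claim follows.

Now let $x$ be as in the lemma and $y=g_{-t}x$. We may assume
$\sys(y)\geq e^{-\eta_0t}$. In edge coordinates at $y$, complete the absolute
classes $a,b$ of $y$ to a frame $f\in G$ with $\|f\|\leq e^{C\eta_0t}$. These
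completions form a subset of Haar measure at least one of a coset of
$Sp(2g-2,\R)$. Put $d_t={\rm diag}(e^t,e^{-t},1,\dots,1)$, so that the first
two vectors of $fd_t$ are the classes $a,b$ of $x$.

Write $\mu$ in the frame $fd_t$, in blocks of sizes $2$ and $2g-2$. The bound
on $D_t(\mu)$ shows that the diagonal blocks of $\mu^{\pm1}$ have norm at most
$e^{C\eta_0t}$, and that the lower left blocks have norm at most
$e^{(C\eta_0-\lambda)t}$. As $\mu$ is symplectic, the latter also holds for
the upper right blocks. So $fd_t\in\mathcal B(e^{-\lambda t/2})$ if $\eta_0$ is
small.

On the set considered, the law of the absolute classes $(a,b)$ of $y$ has
density at most $e^{C\eta_0t}$. The ball $\|f\|\leq e^{C\eta_0t}$ covers
$\Gamma\backslash G$ with multiplicity at most $e^{C\eta_0t}$, and right
multiplication by $d_t$ preserves the volume. So the measure in question is at
most
$e^{C\eta_0t}\,{\rm vol}(\Gamma\backslash\mathcal B(e^{-\lambda t/2}))$, which
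is exponentially small for small $\eta_0$.
\end{proof}

Fix $\eta>0$ such that $6\eta$ is smaller than $\eta_0$, than $\lambda$, and
than the gap between $\lambda$ and the next exponent on $H_0$. For a marking
$\gamma$ of $(x,x')$, let $T(\gamma)$ be the set of $s\in\R$ for which $\gamma$
is $2$-bilipschitz for the norms $\|\cdot\|_{R_sx'}$ and $\|\cdot\|_{R_sx}$.
By \eqref{chart}, $0\in T(\gamma)$ if $\gamma$ is a local marking.

\begin{lemma}\label{heavy}
There is $\delta_0>0$ with the following property. If $x$ and $x'$ lie outside
a negligible set and
$\Leb(T(\gamma)\cap[-e^t,e^t])\geq e^{(1-\delta_0)(t-1)}$, then
$D_t(\gamma)\leq e^{3\eta t}$. Up to sign there is at most one such marking.
\end{lemma}
\begin{proof}
Apply Proposition \ref{growth}(1),(2) and Lemma \ref{distortion} to the unit
REL segment through $g_{-t}x$. Outside a negligible set of $x$, every class $c$
satisfies
\[
e^{-\eta t}|c|_{x,t}\leq\|c\|_{R_sx}\leq e^{\eta t}|c|_{x,t}
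\]
for all $|s|\leq e^t$ outside a set of measure $e^{(1-2\delta_0)t}$. So for
every class $c$ on $X'$ there is $s\in T(\gamma)$ for which this holds both for
$(x',c)$ and for $(x,\gamma c)$. This bounds $D_t(\gamma)$. Uniqueness follows
from Lemma \ref{noauto}.
\end{proof}

Call $\gamma$ \emph{$t$-heavy} if
$\Leb(T(\gamma)\cap[-e^t,e^t])\geq e^{(1-\delta_0)t}$. Call it \emph{tame} if
$\limsup_{t\to\infty}t^{-1}\log D_t(\gamma)\leq3\eta$. Almost surely, tameness
is preserved by $g_t$ and $R_s$, because these change the norms
$|\cdot|_{x,t}$ by factors which stay bounded as $t\to\infty$. By Lemma
\ref{noauto} and the Borel--Cantelli lemma, $\nu$-almost every pair has at
most one tame marking up to sign.

\begin{lemma}\label{tame}
\begin{enumerate}
\item For every $\kappa>0$ there is $\epsilon>0$ such that the pairs $(x,x+v)$
with $\|v\|_x\leq\epsilon$ whose local marking is not tame have $\nu$-measure
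at most $\kappa$.
\item For $\nu$-almost every pair, a tame marking maps $H_0(x')$ to $H_0(x)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $E_j$ be the set of pairs which have a marking $\gamma$ with
$0\in T(\gamma)$ that is $j$-heavy but not $(j+1)$-heavy. Let $(x,x')$ satisfy
Lemma \ref{heavy} for $t=j+1$, and consider the times $s\in[0,e^j]$ with
$(R_sx,R_sx')\in E_j$. Transported to $(x,x')$, the corresponding markings all
satisfy the assumption of that lemma. So they agree up to sign with one
marking $\gamma$, and all these times lie in $T(\gamma)$. At each of them
$\gamma$ is not $(j+1)$-heavy, so their measure is at most
$e^{(1-\delta_0)(j+1)}$. By invariance, $\nu(E_j)\leq Ce^{-\delta j}$.

Choose $j_0$ with $\sum_{j\geq j_0}\nu(E_j)\leq\kappa/2$. If $\epsilon$ is
small, then by Lemma \ref{distortion} the local marking is $j_0$-heavy for $x$
outside a set of measure $\kappa/2$. Outside the sets $E_j$, $j\geq j_0$, it is
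then $j$-heavy for all $j\geq j_0$. Lemma \ref{heavy} and the Borel--Cantelli
lemma give (1).

For (2), let $c$ be the real or the imaginary part of the absolute class of
$\omega'$. Then $|c|_{x',t}=1$, so the backward exponent of $(\gamma c)_0$ is
at most $-\lambda+3\eta$. Thus $(\gamma c)_0\in\ell^+(x)$. Up to sign, this
vector is a function of the pair which is invariant under the flow. Suppose
that it is nonzero on a set of positive measure, and condition $\nu$ on this
set. By ergodicity the first marginal is still $m$. The conditional median of
the length of the vector, given $x$, defines a section which is excluded by
Lemma \ref{novector}. So $\gamma$ matches the planes spanned by the real and
imaginary parts of the two forms, and hence their complements.
\end{proof}

By part (2), if the local marking of $(y,y+v)$ is tame, then almost surely
\begin{equation}\label{shape}
v=(\alpha a+\beta b+w)+i(\alpha'a+\beta'b+w'),\qquad w,w'\in Z .
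\end{equation}
We have to exclude the component $\alpha'a+w'$, which the backward Teichm\"uller
flow expands. Given $C_0$, let $\mathcal D_S$ be the set of pairs $(y,y+v)$
with tame local marking, where $v$ has the form \eqref{shape} and
\[
\|v\|_y\leq1/5,\qquad|\beta|+|w|\leq S^{-C_0},\qquad
\|\alpha'a+w'\|_y\geq1/100 .
\]

\begin{lemma}\label{rare}
If $C_0$ is sufficiently large, then $\nu(\mathcal D_S)\leq CS^{-\delta}$.
\end{lemma}
\begin{proof}
Put $\sigma=\theta\log S$ for a small $\theta>0$ to be chosen. We bound the
expected proportion of times $s\in[0,S]$ with $(R_sy,R_sy')\in\mathcal D_S$.
We may discard the times at which $\sys(R_sy)<e^{-\sigma/2}$, and those at
which one of the two points is exceptional for Lemma \ref{heavy} with
$t=\sigma$. Treating the two signs separately, we may assume that the local
marking is the same tame marking $\gamma$ at all these times. They lie in
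$T(\gamma)$. Cutting $[0,S]$ into intervals of length $e^\sigma$ shows that the
times in $T(\gamma)$ at which $\gamma$ is not $\sigma$-heavy have proportion at
most $Ce^{-\delta_0\sigma}$, and we discard them too. Let $\mathcal T$ be the
set of remaining times. At each of them,
$D_\sigma(\gamma)\leq e^{3\eta\sigma}$.

\emph{Step 1: The displacement is almost constant.} For $s\in\mathcal T$ the
local segment defines an integral isomorphism
$\tilde\gamma_s:H(y')\to H(y)$ which lifts $\gamma$ and is the identity on
$Z$. The displacement at time $s$ is $\tilde\gamma_s[\omega']-[\omega]$. Its
coefficients $\alpha,\beta,\alpha',\beta'$ depend only on $\gamma$. The real
part of the form of $R_sy$ is $a+sz$, so the vectors
\[
w(s)+\alpha sz\quad\text{and}\quad w'(s)+\alpha'sz
\]
depend only on $\tilde\gamma_s$. Between two times $s,s'$, the first one
changes by $(\tilde\gamma_{s'}-\tilde\gamma_s)[{\rm Re}\,\omega']$.

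Outside a set of pairs of measure $C/S$, both systoles are at least $1/S$ and
Lemma \ref{distortion} holds at $y$ and $y'$ with $K=S$. Then the
$\tilde\gamma_s$ are integer matrices with entries at most $S^C$ in edge
coordinates. The set where a given nonzero integral linear form in
$[{\rm Re}\,\omega']$ has absolute value at most $\rho$, and where
$\sys(y')\geq1/S$, has measure at most $S^C\rho$. Discarding a further set of
measure $C/S$, we find $C_1$ such that there are at most $S^{C_1}$ maps
$\tilde\gamma_s$, and such that the images of $[{\rm Re}\,\omega']$ under two
distinct ones are at distance at least $S^{-C_1}$. Let $C_0=2C_1+2$.

If $|\alpha|\geq S^{-C_1-2}$, then each of these maps occurs only in an
interval of length $2S^{-C_1}$, so $\Leb(\mathcal T)\leq2$. Otherwise
$w(s)+\alpha sz$ varies by less than $S^{-C_1}$, so all $\tilde\gamma_s$
coincide. Then $w'(s)+\alpha'sz$ is constant. By \eqref{relnorm} we have
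$|w'(s)|\leq Ce^{\sigma/2}$. So if $|\alpha'|\geq S^{-1/2}$, then
$\Leb(\mathcal T)\leq CS^{1/2}e^{\sigma/2}$.

In the remaining case $\alpha,\alpha',\beta$ are $O(S^{-1/2})$. So is
$\beta'$, since both surfaces have area one. Moreover $w'(s)$ varies by at
most $S^{-1/4}$ on intervals of length $S^{1/4}$. Let $\mathcal N$ be an
$e^{-11\sigma}$-net of cardinality at most $Ce^{12k\sigma}$ in
$\{n\in Z\mid e^{-\sigma/2}/C\leq|n|\leq Ce^{\sigma/2}\}$. For each such
interval there is one $n\in\mathcal N$ such that at all times of $\mathcal T$
in the interval, the displacement is within $e^{-10\sigma}$ of $in$.

\emph{Step 2: A constant displacement is rare.} For $n\in\mathcal N$ let $Y_n$
be the set of $y\in\Q$ for which there is a point $y+v\in\Q$ with
$\|v\|_y\leq1/5$ and $\|v-in\|_y\leq e^{-10\sigma}$, whose local marking
satisfies $D_\sigma\leq e^{3\eta\sigma}$.

By \eqref{chart}--\eqref{form}, moving $y$ by $O(e^{-10\sigma})$ changes the
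norm $|\cdot|_{y,\sigma}$ by a bounded factor. So every $y$ within
$e^{-10\sigma}$ of $Y_n$ satisfies
\[
\|c\|_{g_{-\sigma}J_ny}\leq Ce^{3\eta\sigma}\|c\|_{g_{-\sigma}y}
\qquad\text{for all }c\in H_0(y).
\]
We have $g_{-\sigma}J_n=J_{e^\sigma n}g_{-\sigma}$,
$|e^\sigma n|\geq e^{\sigma/2}/C$ and $6\eta<\lambda$. By Corollary
\ref{vertical}, the function
$f_n=\max(0,1-e^{10\sigma}d(\cdot,Y_n))$ has integral at most
$Ce^{-\delta\sigma}$.

By Proposition \ref{ergodic}, outside a set of measure
$Ce^{(12k+22)\sigma}S^{-\delta}$, the average of every $f_n$ over the REL
segment of length $S^{1/4}$ exceeds its integral by at most $e^{-\sigma}$.
This exceptional measure is at most a negative power of $S$ if $\theta$ is
small. Together with Step 1, this proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{local}]
Rescaling time, we may assume $|z|=1$. By Lemma \ref{tame}, up to a set of
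arbitrarily small measure, a pair at distance at most $\epsilon$ is of the form
$(x,x+v)$ with tame local marking, with $v$ as in \eqref{shape},
$\|v\|_x\leq2\epsilon$ and $|\beta|+|w|\leq1$. At $g_{-j}x$ the vector
$g_{-j}v$ has the same form, with coefficients
\[
\alpha,\quad e^{-2j}\beta,\quad e^{-j}w,\qquad
e^{2j}\alpha',\quad\beta',\quad e^jw' .
\]
Suppose that $q=\alpha'a+w'\neq0$. The numbers $e^j\|q\|_{g_{-j}x}$ are
unbounded by recurrence, and they grow by a factor at most $e^2$ in each step.
So one of them lies in $[1/100,1/10]$, for an index
$j\geq\frac12|\log\epsilon|-C$. Then
$(g_{-j}x,g_{-j}x')\in\mathcal D_S$ with $S=e^{j/C_0}$. The image of $\nu$
under $g_{-j}\times g_{-j}$ is again a joining. By Lemma \ref{rare} and
summation over $j$, the pairs with $q\neq0$ have measure at most
$C\epsilon^\delta$.

If $q=0$, then $x'=g_tu_rR_{w_0}x$ for some $t,r,w_0$. The set of pairs of this
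form is invariant, and by freeness the parameters are almost surely unique.
The flow fixes $t$ and adds $(e^{-t}-1)sz$ to $w_0$. By Poincar\'e recurrence,
$t=0$ almost surely.
\end{proof}

\section{Conjugacies}\label{conj}

Let $\varphi$ be as in Theorem \ref{main}, and let $N_i=U\times Z_i$ be the
group of horocycle and real REL translations of $\Q_i$.

\begin{lemma}\label{normalizer}
After composition with an element of $N_2$ and a diagonal matrix of
determinant $\pm1$, the map $\varphi$ commutes with $P$.
\end{lemma}
\begin{proof}
Let $\psi$ be another map satisfying the assumptions of Theorem \ref{main},
sufficiently close to $\varphi$ in measure. The average of
$(R_{sz_2}\varphi,R_{sz_2}\psi)_*m_1$ over $s\in[0,1]$ is a joining
concentrated near the diagonal. By Theorem \ref{local},
$\psi(x)\in N_2\varphi(x)$ on a set of positive measure. The element of $N_2$
is unique and invariant under the ergodic map $R_{z_1}$. Thus $\psi=n\varphi$
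for some $n\in N_2$.

Apply this to $\psi=\varphi\circ n$ for small $n\in N_1$. We obtain a
homomorphism $\Theta:N_1\to N_2$ with $\varphi n=\Theta(n)\varphi$. Its graph
is closed, so it is linear. As $\Theta(z_1)=z_2$, the map $\varphi$
intertwines the two flows. So we may also take $\psi=g_{-t}\varphi g_t$ for
small $t$. This gives a homomorphism $t\mapsto h_t\in g_tN_2$ with
$\varphi g_t=h_t\varphi$.

The group $\{g_t\}\ltimes N_2$ acts affinely on $N_2$, and $h_1$ is expanding.
Its unique fixed point is fixed by all $h_t$. After composing $\varphi$ with an
element of $N_2$, we therefore have $h_t=g_t$. Now $\Theta$ commutes with
conjugation by $g_t$, which scales $U$ by $e^{2t}$ and $Z_i$ by $e^t$. So
$\Theta(u_r)=u_{cr}$ for a real number $c$, and $c\neq0$ since $U$ is ergodic.
A diagonal matrix of determinant $\pm1$ normalizes $c$ to $1$.
\end{proof}

From now on $\varphi$ is any $P$-equivariant map with $\varphi_*m_1=m_2$. After
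a change on a null set, it is equivariant at every point of an invariant conull
set. We extend it homogeneously to differentials of arbitrary area. It then
commutes with all positive diagonal matrices.

Let $\inj(x)$ be the largest $\rho\leq1/4$ such that $v\mapsto x+v$ is
injective for $\|v\|_x<\rho$. It is positive almost everywhere, and
$\log\inj$ is $2$-Lipschitz along $g_t$-orbits. By the ergodic theorem and
recurrence, $t^{-1}\log\inj(g_tx)\to0$ almost surely as $|t|\to\infty$. The
next proof uses polynomial divergence of horocycles as in \cite{R82}.

\begin{lemma}\label{holder}
There is $\theta>0$ such that $\varphi$ is $\theta$-H\"older on compact sets of
measure arbitrarily close to one.
\end{lemma}
\begin{proof}
Let $y,y+v\in\Q_2$ with $v$ small. Write $v=(\alpha a+v_1)+i(\alpha'a+v_2)$
with $v_1,v_2\in b^\perp$. At $u_ry$, the component in $b^\perp$ of the real
part of $u_rv$, taken along $a+rb$, is
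\[
q(r)=v_1+r(v_2-\alpha b)-r^2\alpha'b .
\]
Equality of areas gives $\alpha+\la a,v_2\ra=O(\|v\|^2)$. So one of the three
coefficients of $q$ has norm at least $\|v\|/C$, and
\begin{equation}\label{quadratic}
\Leb\{|r|\leq1\mid\|q(r)\|\leq\rho\}\leq C(\rho/\|v\|)^{1/2}.
\end{equation}

Put $\eta=(1-\lambda)/4$ and $\rho_n=e^{-\eta n}/M$. For large $M$ there is a
compact set $K\subset\Q_2$ of measure close to one such that for $x\in K$ and
$n\geq0$,
\[
\inj(g_{-n}x)\geq100\rho_n,\qquad
\|g_{-n}v\|_{g_{-n}x}\leq Me^{-2\eta n}\|v\|_x\quad(v\in b^\perp).
\]
We claim that there is $\epsilon>0$ with the following property. Let
$t\in\mathbb N$. If $g_tu_rx\in K$ and $d(g_tu_rx,g_tu_rx')\leq\epsilon$ for
half of all $r\in[0,1]$, then $d(x,x')\leq Ce^{-\eta t}$.

For such an $r$, transport the small displacement between the two points by
$g_{-n}$, and let $n(r)$ be the first $n$ for which its norm is at least
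$\rho_n$. If $n(r)>t$ for some $r$, then the claim holds. At time $n=n(r)$ the
norm is at most $e^3\rho_n$, and the component in $b^\perp$ of the real part
has norm at most $Ce^{-2\eta n}$. For fixed $n\leq t$, cut the horocycle arc
$g_{t-n}u_{[0,1]}x$ into unit arcs. By the bound on $\inj$, the displacements
at two points with $n(r)=n$ on the same unit arc correspond under the horocycle
flow. So \eqref{quadratic} gives $\Leb\{r\mid n(r)=n\}\leq Ce^{-\eta n/2}$.
As $\epsilon\to0$, the smallest possible value of $n(r)$ tends to infinity.
The sum of these measures is then less than $1/2$, which proves the claim.

Choose a compact set $K_1\subset\varphi^{-1}K$ of measure greater than $0.9$
on which $\varphi$ is continuous. By the ergodic theorem and the theorems of
Fubini and Egorov, there are compact sets $A$ of measure arbitrarily close to
one, on which $\varphi$ is continuous, with the following property. For
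$y\in A$ and all large $T$, we have $g_tu_ry\in K_1$ for a proportion at least
$0.8$ of the pairs $(t,r)\in(\mathbb N\cap[T,2T])\times[0,1]$. If $y,y'\in A$
and $d(y,y')\leq e^{-5T}$, then the claim applies to $\varphi(y),\varphi(y')$
for some $t\in[T,2T]$. This gives the lemma with $\theta=\eta/5$.
\end{proof}

We call a map between period charts \emph{linear} if it is the
complexification of a real linear map.

\begin{lemma}\label{linear}
Almost every point has a neighborhood on which $\varphi$ agrees almost
everywhere with a linear map.
\end{lemma}
\begin{proof}
\emph{Step 1: Real and imaginary parts.} Let $\kappa$ be much smaller than
$\theta(1-\lambda)$, and let $A$ be a set from Lemma \ref{holder} of measure
greater than $1-\kappa$. Choose a compact set $A_0\subset A$ of positive
measure such that, uniformly for $y\in A_0$ and large $t$,
\begin{itemize}
\item the segment $g_{[-t,0]}y$ spends time at most $2\kappa t$ outside $A$,
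\item $\inj(g_{-t}\varphi(y))\geq e^{-\kappa t}$,
\item $g_{-t}$ contracts $b^\perp$ at $y$ at least by the factor
$e^{-(1-\lambda)t/2}$,
\end{itemize}
and such that the analogous statements hold in forward time for $ia^\perp$.

Let $y\in A_0$ and $y+v\in\R_+A_0$, with $v$ real and small. A matrix
${\rm diag}(c,1)$ close to the identity maps $y+v$ to a point
$y_1\in y+b^\perp$, and $y_1\in g_{[-1,1]}A_0$. For large $t$, the backward
orbits of $y$ and $y_1$ are simultaneously in $A$ at some time in
$[t,(1+6\kappa)t]$. So for all $t\geq0$,
\[
d(g_{-t}\varphi(y),g_{-t}\varphi(y_1))\leq
Ce^{12\kappa t}\bigl(e^{-(1-\lambda)t/2}\|v\|\bigr)^\theta .
\]
This tends to zero, and it stays far below $\inj(g_{-t}\varphi(y))$. Thus
$\varphi(y_1)=\varphi(y)+v'$ for a small vector $v'$ with
$\|g_{-t}v'\|\to0$. By \eqref{mono}, $v'$ is real. Hence $\varphi(y+v)$ also
differs from $\varphi(y)$ by a small real vector. The same argument applies to
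imaginary displacements.

So in suitable period charts there is a set $E$ of positive measure on which
$\varphi(a+ib)=F(a)+iG(b)$, for measurable maps $F,G$. Equivariance under $U$
gives
\begin{equation}\label{additive}
F(a+rb)=F(a)+rG(b)\qquad\text{if }(a,b),(a+rb,b)\in E .
\end{equation}

\emph{Step 2: Linearity on a set of positive measure.} Remove from $E$ those
fibers $\{b={\rm const}\}$ which are null. Choose a product of balls in which
$E$ has density at least $0.99$, and fix a small $r>0$. For every small $h$,
the four points
\[
(a-rb,b),\quad(a,b),\quad(a-rb,b+h),\quad(a+rh,b+h)
\]
lie in $E$ for a proportion at least $0.9$ of the pairs $(a,b)$ in this
product. For such pairs, \eqref{additive} gives
$r(G(b+h)-G(b))=F(a+rh)-F(a)$. So $G(b+h)-G(b)$ has one value $L(h)$ for a
proportion at least $0.9$ of all $b$. The map $L$ is measurable and additive
near zero, and hence linear.

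Thus $G-L$ takes equal values on a set of pairs of positive measure, so it is
constant on a set of positive measure. The constant vanishes by homogeneity.
We may therefore shrink $E$ so that $G=L$ on $E$, and then remove its null
fibers $\{a={\rm const}\}$. By \eqref{additive}, $F-L$ takes equal values on a
set of pairs of positive measure. As before we conclude that $\varphi=L$ on a
set of positive measure.

\emph{Step 3: Propagation.} By ergodicity of $g_t$, countably many sets on
which $\varphi$ is linear cover almost everything. This attaches a linear map
$L_y$ to almost every $y$, equivariantly under $g_t$. There is a compact set
$A_1\subset\Q_1$ of measure greater than $1/2$ such that
\begin{equation}\label{propagate}
\varphi(y+v)=\varphi(y)+L_yv,\qquad L_{y+v}=L_y
\end{equation}
whenever $y,y+v\in A_1$ and $v$ is sufficiently small.

For almost every $y$ and almost every small $v\in b^\perp$, the backward orbits
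of $y$ and $y+v$ are asymptotic, and they are simultaneously in $A_1$ at
arbitrarily large times. By equivariance, \eqref{propagate} holds for $(y,v)$.
Using the matrices ${\rm diag}(c,1)$, it holds for almost every small real $v$.
In the same way it holds for almost every small imaginary $v$. Composing the
two displacements and applying Fubini's theorem gives the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Lemma \ref{normalizer} it suffices to show that a $P$-equivariant map
$\varphi$ is a renumbering, up to the sign of the differential.

Linear maps commute with the action of matrices. So
$\varphi(\bar u_ry)=\bar u_r\varphi(y)$ for almost every $y$ and almost all
sufficiently small $r$, and then for almost all $r$ by conjugation with $g_t$.
Thus $\varphi$ is $SL(2,\R)$-equivariant. The set $\mathcal U$ of points
without automorphisms which have a neighborhood as in Lemma \ref{linear} is
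open, conull and invariant. By \cite{EMM15}, its complement is a finite union
of proper affine invariant manifolds, so it has real codimension at least two.

The maps $L_y$ are surjective because $\varphi_*m_1=m_2$. They preserve the
intersection form because $\varphi$ preserves area. So they induce symplectic
isomorphisms $\bar L_y$ of the absolute real cohomology groups, and the genera
agree.

We claim that $\bar L_y$ preserves the Hodge structure. The Hodge structures
of $hy$ and of $h\varphi(y)$, identified by $\bar L_y$, define two holomorphic
maps from the Teichm\"uller disk of $y$ to the bounded model of the Siegel
space. Let $y$ be typical. Along almost every radius both maps converge, by
Fatou's theorem. The first limit lies in the Shilov boundary since no Lyapunov
exponent vanishes. By recurrence, the two maps are at bounded Siegel distance
along a sequence tending to the end of the radius. Points of the Shilov
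boundary are one-point boundary components, so the two limits agree. A bounded
holomorphic map is determined by its radial limits, and the claim follows.

Next we show that $\bar L_y$ is integral. The preimage $\mathcal L$ of the
integral lattice is unimodular for the intersection form, and it is locally
constant on $\mathcal U$. Loops can be pushed into $\mathcal U$, so
$\mathcal L$ is invariant under the monodromy of $\Q_1$. A full twist in a
cylinder whose core curve is dual to the class $c$ has monodromy
$v\mapsto v\pm\la v,c\ra c$. Hence $\mathcal L\cap\R c=\Z\mu_cc$ for some
$\mu_c>0$. By unimodularity there is $v\in\mathcal L$ with
$\la v,\mu_cc\ra=1$. So $c/\mu_c\in\mathcal L$, and $\mu_c\leq1$.

The component $\Q_1$ contains a surface consisting of a single horizontal
cylinder \cite{Z08}, with core class $c_0$. Each horizontal saddle connection
appears on both of its sides, and joining the two copies gives a cylinder with
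core class $c_j$ and $\la c_0,c_j\ra=\pm1$. Then $\mu_{c_0}\mu_{c_j}$ is a
positive integer, so all these numbers $\mu$ equal one. The classes $c_0,c_j$
generate $H^1(X;\Z)$. Thus $\mathcal L$ contains $H^1(X;\Z)$, and the two
lattices coincide by unimodularity.

So $\bar L_y$ is an isomorphism of polarized integral Hodge structures. By the
Torelli theorem, $\pm\bar L_y$ is induced by an isomorphism of Riemann
surfaces. It follows that $\varphi(y)=\pm\pi(y)$ for a renumbering $\pi$. By
ergodicity of $g_t$, one choice of the sign and of $\pi$ is valid almost
everywhere. Undoing the normalization of Lemma \ref{normalizer} gives the
formula for $\varphi$, and $z_2=\alpha\,\pi(z_1)$ follows from freeness of the
action.
\end{proof}

\end{document}
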